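\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{prop}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{MT}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Standing Waves on Deep Water]{Three-Dimensional Standing Gravity Waves on Infinitely Deep Water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth standing waves for the three-dimensional pure gravity water wave equations in infinite depth. They bifurcate from every three-dimensional mode of every rectangular basin, and from the hexagonal pattern, for a set of amplitudes of density one at zero. No condition is placed on the aspect ratio. The proof uses a Lyapunov-Schmidt reduction to an infinite dimensional kernel, averaging, a virial estimate and a Nash-Moser iteration.
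\end{abstract}

\maketitle

\section{Introduction}\label{In}

The gravity water wave system
\begin{equation}\label{WW}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)},\qquad x\in\R^2,
\end{equation}
describes the irrotational motion of a perfect fluid filling the region $\{x_3<\eta(t,x)\}$, see \cite{Z,CS}. Here $G(\eta)\psi=(\Phi_{x_3}-\nabla\eta\cdot\nabla\Phi)|_{x_3=\eta}$, where $\Phi$ is harmonic in the fluid, equals $\psi$ on the surface, and has gradient tending to $0$ as $x_3\to-\infty$. A standing wave is a solution which is periodic in space and time, with $\eta$ even and $\psi$ odd in $t$. We prove that \eqref{WW} has smooth standing waves which depend on both horizontal variables. The precise statement is at the end of Section \ref{SM}.

The question comes from the sloshing of water in a deep rectangular basin. After scaling, the three-dimensional normal modes of such a basin are
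\begin{equation}\label{mode}
\eta=\cos t\,\cos(\alpha_1x_1)\cos(\alpha_2x_2),\qquad \alpha_1^2+\alpha_2^2=1,\quad \alpha_1,\alpha_2>0.
\end{equation}
One asks whether they persist in the nonlinear problem. There are three obstacles. First, the dispersion relation is $l^2=|k|$, so the linearized problem has an infinite dimensional kernel for every aspect ratio. Second, the nonzero values of $l^2-|k|$ accumulate at $0$, while the equation is quasilinear in two space dimensions. Third, there is no depth or surface tension to vary. The small divisors have to be controlled by the amplitude alone.

Our strategy rests on a sign. As the amplitude grows, the frequency of the wave decreases relative to the frequencies of the free oscillations that resonate with it. We prove this in two forms. On the kernel it is an explicit inequality, which makes the bifurcation equation nondegenerate and gives a formal solution to all orders. At high frequency it is the positivity of a symbol averaged along straight lines, which shows that few amplitudes are resonant. For the other amplitudes, averaging in time gives an approximate inverse of the linearized operator that enlarges Fourier supports only by a fixed factor. A Nash-Moser iteration with slowly growing scales then corrects the formal solution.

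Standing waves have a long history. For two-dimensional flow, Penney and Price \cite{PP} computed an expansion in the amplitude, and Amick and Toland \cite{AT} showed that it can be continued to all orders. Existence was proved by Plotnikov and Toland \cite{PT} in finite depth and by Iooss, Plotnikov and Toland \cite{IPT} in infinite depth. Alazard and Baldi \cite{AB} included surface tension, and quasi-periodic standing waves were obtained in \cite{BM,BBHM}. All of these results have one horizontal variable. In three dimensions, Verma and Keller \cite{VK} computed the first terms of the expansion in 1962, and numerical studies include \cite{BS,RW}. The three-dimensional existence theorems known to us concern traveling waves. Steady doubly periodic waves were constructed by Craig and Nicholls \cite{CN} with surface tension, and by Iooss and Plotnikov \cite{IP1,IP2} without it. Recently Feola, Montalto and Terracina \cite{FMT} obtained quasi-periodic traveling waves for most finite depths. Their proof uses a generic lattice, wave vectors of distinct lengths, and conservation of momentum. It does not cover \eqref{mode}, which consists of four waves of equal length. To our knowledge, the existence of three-dimensional standing waves on deep water has remained open.

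We use several known techniques. The good unknown is taken from \cite{L,AM}, and the change to Lagrangian variables follows \cite{PT,IPT}. Averaging for sublinear dispersion was developed in \cite{BBHM,Mo,BGMR}. Controlling small divisors by monotonicity in a parameter is familiar from \cite{BB}. We obtain the monotonicity by a positive commutator argument in the spirit of \cite{Mou}, using defect measures \cite{G}. Holomorphic dependence on shrinking parameter neighborhoods is used as in \cite{CW}. In contrast with \cite{IPT,FMT}, we do not reduce the linearized operator to constant coefficients in space by pseudodifferential calculus, and we need no tame estimates for the reduction.

Section \ref{SM} fixes the notation and states the theorem. Section \ref{NF} contains the normal form of the linearized operator. The theorem is proved in Section \ref{proof}.

\section{Set Up and Main Result}\label{SM}

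We treat two kinds of patterns, each given by a set $\cP$ of unit vectors.
\begin{enumerate}
\item[(R)] $\cP=\{\pm p_1,\pm p_2\}$, where $p_1=(\alpha_1,\alpha_2)$, $p_2=(\alpha_1,-\alpha_2)$, and $\alpha_1,\alpha_2$ are as in \eqref{mode}.
\item[(H)] $\cP=\{\pm p_1,\pm p_2,\pm(p_1+p_2)\}$, where $|p_1|=|p_2|=1$ and $p_1\cdot p_2=-\frac12$.
\end{enumerate}
Let $\Gamma=\Z p_1+\Z p_2$, and let $\T$ be the flat torus whose characters are $e_k=e^{ik\cdot x}$, $k\in\Gamma$. Put
\[
w=\sum_{p\in\cP}e_p,\qquad \kappa=\#\cP,\qquad D=(-\Delta)^{1/2}.
\]
In case (R), $w=4\cos(\alpha_1x_1)\cos(\alpha_2x_2)$.

We work on $(\R/2\pi\Z)\times\T$ with normalized measure. The Sobolev norms in $(t,x)$ are $\|\cdot\|_s$, and the $L^2$ norm and product are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. Let $\cS$ be the space of real pairs $u=(\eta,\psi)$, with $\eta$ even and $\psi$ odd in $t$, which have the following symmetry. In case (R) they are even in $x_1$ and in $x_2$, and invariant under $(t,x_1)\mapsto(t+\pi,x_1+\pi/\alpha_1)$. The last condition says that the mode $e^{ilt}e_k$, $k=j_1p_1+j_2p_2$, occurs only if
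\begin{equation}\label{parity}
l\equiv j_1+j_2\pmod 2.
\end{equation}
In case (H) they are invariant under rotation by $\pi/3$. Let $P_N$ be the Fourier projection onto $\{|l|,|k|\le N\}$, and let $E_N=P_N\cS$.

The pair $u(\om t,x)$ solves \eqref{WW} if and only if
\[
F(u,\om):=\Big(\om\psi_t+\eta+\frac12|\nabla\psi|^2-\frac12(1+|\nabla\eta|^2)B^2,\ -\om\eta_t+G(\eta)\psi\Big)=0.
\]
Here and below
\[
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta.
\]
The map $F$ preserves $\cS$ and commutes with translations. It is the gradient of $\frac12\la\psi,G(\eta)\psi\ra+\frac12\|\eta\|^2-\om\la\psi,\eta_t\ra$, so $L=L(u,\om):=d_uF(u,\om)$ is symmetric.

We use the following standard properties of the Dirichlet-Neumann operator.
\begin{enumerate}
\item[(G1)] Near $0$, the map $\eta\mapsto G(\eta)$ is analytic from $H^4(\T)$ to $\mathcal L(H^4(\T),H^2(\T))$, see \cite[Theorem 4.13]{NWZ} and also \cite{BMV}. Its expansion $D+G_1+G_2+\cdots$ begins with \cite{CS}
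\[
G_1=-\dv\eta\nabla-D\eta D,\qquad G_2=D\eta D\eta D-\tfrac12(D^2\eta^2D+D\eta^2D^2).
\]
\item[(G2)] The derivative of $G(\eta)\psi$ with respect to $\eta$ in the direction $h$ is $-G(\eta)(Bh)-\dv(Vh)$, see \cite{L}.
\item[(G3)] For smooth $\eta$, $G(\eta)$ is a symmetric classical pseudodifferential operator of order $1$, depending smoothly on $\eta\in C^\infty$. Its principal symbol is $(|\xi|^2+(\nabla\eta\cdot\xi^\perp)^2)^{1/2}$, see \cite{AM,L}.
\end{enumerate}
By (G1), $F$ is bounded and holomorphic from a complex neighborhood of $(0,1)$ in $H^8\times\mathbb C$ to $H^2$.

Finally, let
\begin{equation}\label{om2}
f(s)=\frac{s-1}4-\frac{3s^4}{64}+\frac{s^2(1-s)^2}{4(4-s)},\qquad
\om_2=\frac1\kappa\la w^2,f(D)w^2\ra,\qquad \om(\ep)=1+\om_2\ep^2.
\end{equation}
Only $0\le s\le2$ occurs here. With $s=1+y$ we have
\[
64(4-s)f(s)=(s-2)(9-6y+36y^2+22y^3+3y^4),
\]
and the last factor is positive for $|y|\le1$. Hence $f\le0$ on $[0,2]$. Since $f(0)=-\frac14$ and $w^2$ has mean $\kappa$, it follows that
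\begin{equation}\label{twist}
-4\om_2\ge\kappa.
\end{equation}

\begin{MT}
Let $\cP$ be of type (R), with arbitrary $\alpha_1,\alpha_2$ as in \eqref{mode}, or of type (H). There is a Borel set $\mathcal E\subset(0,1)$, with
\[
|(0,\ep_0)\setminus\mathcal E|=O(\ep_0^m)\quad\text{as }\ep_0\to0,\ \text{for every }m,
\]
such that for each $\ep\in\mathcal E$ there is $u^\ep\in\cS\cap C^\infty$ for which $u^\ep(\om(\ep)t,x)$ solves \eqref{WW}. Moreover, there are trigonometric polynomials $u_j\in\cS$, with $u_1=(w\cos t,-w\sin t)$, such that
\[
\Big\|u^\ep-\sum_{j=1}^m\ep^ju_j\Big\|_s=O(\ep^{m+1})\quad\text{as }\ep\to0\text{ in }\mathcal E,\ \text{for all }m,s.
\]
\end{MT}

In case (R) the symmetry implies that no fluid crosses the vertical planes $\alpha_1x_1\in\pi\Z$ and $\alpha_2x_2\in\pi\Z$. By scaling, the theorem therefore continues every mode $\cos(j_1\pi x_1/L_1)\cos(j_2\pi x_2/L_2)$, $j_1,j_2\ge1$, of an infinitely deep basin with arbitrary sides $L_1,L_2$. The square basin is included.

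\section{Normal Form Transformations}\label{NF}

In this section we transform $L$ into an operator of Hill type and then average out its time dependence. The outcome is a frequency cutoff which almost commutes with $L$.

We write $\Psi^\beta$ for the smooth $2\pi$-periodic families of pseudodifferential operators on $\T$ with symbols in $S^\beta_{1,0}$. To avoid counting derivatives we work along \emph{null sequences}. These are sequences of smooth $(u,\om)\in\cS\times\R$ converging to $(0,1)$ in $C^\infty\times\R$. We omit the index and discard finitely many terms when needed. All bounds below are uniform along the sequence.

Let $\mathcal D=\om\p_t+V\cdot\nabla$ and $a=1+\mathcal DB$. For $h=(h_1,h_2)$ put $\varphi=h_2-Bh_1$. By (G2),
\[
(Lh)_2=\mathcal D^*h_1+G(\eta)\varphi,\qquad (Lh)_1+B(Lh)_2=ah_1+\mathcal D\varphi.
\]
Therefore
\begin{equation}\label{square}
\la Lh,h\ra=\|\zeta\|^2-\la a^{-1}\mathcal D\varphi,\mathcal D\varphi\ra+\la G(\eta)\varphi,\varphi\ra,\qquad
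\zeta=a^{1/2}h_1+a^{-1/2}\mathcal D\varphi.
\end{equation}
Let $Y(t,\cdot)$ be the flow defined by $\om Y_t=V(t,Y)$ and $Y(\frac\pi2,x)=x$. Since $V$ is odd in $t$, $Y$ is even in $t$. Thus $Y(\pi)=Y(-\pi)$, and $Y$ is periodic. Define
\begin{equation}\label{defM}
\begin{gathered}
\rho=\frac{\det\nabla Y}{a\circ Y},\qquad \Lambda(\varphi\circ Y)=\det\nabla Y\,(G(\eta)\varphi)\circ Y,\qquad v=\om\rho^{1/2}\,\varphi\circ Y,\\
M=\om^{-2}\rho^{-1/2}\Lambda\rho^{-1/2}-\rho^{-1/2}(\rho^{1/2})_{tt},\qquad \cH=\p_t^2+M,\qquad Th=(\zeta,v).
\end{gathered}
\end{equation}

\begin{Lemma}\label{Hill}
We have $L=T^*\operatorname{diag}(1,\cH)\,T$. The operators $T^{\pm1}$, and the first derivative of $T$ with respect to $(u,\om)$, map $H^{s+1}$ to $H^s$ for all $s$. If $h\in\cS$, then $v$ is odd in $t$ and
\begin{equation}\label{hv}
\|h\|\le C(\|\zeta\|+\|v_t\|).
\end{equation}
The operator $M\in\Psi^1$ is real, symmetric and classical, and depends smoothly on $(u,\om)$. With $X=(Y,\eta\circ Y)$, its principal symbol is
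\begin{equation}\label{symbM}
\om^{-2}\rho^{-1}\,|(\xi^\perp\cdot\nabla)X|.
\end{equation}
\end{Lemma}

\begin{proof}
Since $(\mathcal D\varphi)\circ Y=\om(\varphi\circ Y)_t$, a change of variables and an integration by parts give
\[
\la a^{-1}\mathcal D\varphi,\mathcal D\varphi\ra=\|\rho^{1/2}(\rho^{-1/2}v)_t\|^2=\|v_t\|^2+\la\rho^{-1/2}(\rho^{1/2})_{tt}\,v,v\ra.
\]
So \eqref{square} equals $\|\zeta\|^2+\la\cH v,v\ra$. The bounds follow from the formulas for $\zeta$ and $v$, using $\|v\|\le\|v_t\|$ for odd $v$. The statements on $M$ follow from (G3) and the identity $(\det A)(A^{-T}\xi)^\perp=A\xi^\perp$ for $2\times2$ matrices.
\end{proof}

We call an operator on $\R^2$-valued functions of $(t,x)$ \emph{scale preserving of order $d$} if it has two properties. It maps $H^{s+d}$ to $H^s$ for all $s$. For some $C$, its matrix elements between frequencies $\nu=(l,k)$ and $\nu'$ are $O((\la\nu\ra+\la\nu'\ra)^{-\infty})$ whenever $\la\nu\ra/\la\nu'\ra\notin[C^{-1},C]$.

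This class is closed under products and adjoints. If $U$ belongs to it and $C$ is large, then
\begin{equation}\label{local}
(1-P_{CN})UP_N\ \text{ and }\ P_NU(1-P_{CN})\ \text{ are }O(N^{-\infty})\text{ from }H^{-s}\text{ to }H^s,\ \text{for all }s.
\end{equation}
The class contains differential operators and the elements of $\Psi^\beta$. By nonstationary phase it contains composition with $Y$ and with its inverse.

It also contains $e^{iZ}$, with order $0$, for self-adjoint $Z\in\Psi^{1/2}$. Indeed, the flow of $iZ$ is bounded on each $H^s(\T)$ by the energy estimate. By Duhamel's formula, a $j$-fold commutator of $e^{iZ}$ with $\p_t,\p_x$ then loses at most $j/2$ derivatives in $x$. This gives boundedness on $H^s$, and the bound $C_j\la k\ra^{j/2}|\nu-\nu'|^{-j}$ for the matrix elements.

\begin{prop}\label{average}
Fix $m'$ and identify $\R^2$ with $\mathbb C$. Along a null sequence,
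\[
L=U_1\cA U_2,\qquad \cA=\p_t+i\mu+R,
\]
where $U_1^{\pm1}$ and $U_2^{\pm1}$ are scale preserving of order $3$, and $\mu e_k=\mu_ke_k$ with real constants $|\mu_k|\le C\la k\ra^{1/2}$. The operator $R$ is real linear, and its matrix elements between $(l,k)$ and $(l',k')$ are bounded by $C(\la l-l'\ra\la k\ra\la k'\ra)^{-m'}$.
\end{prop}

\begin{proof}
\emph{First order form.} If $v'=v_t-\zeta$, then $(v_t-v',\,v'_t+Mv)=(\zeta,\,\cH v-\zeta_t)$. So triangular differential operators of order $1$ turn $\operatorname{diag}(1,\cH)$ into this first order Hamiltonian system.

Choose a real symmetric $S\in\Psi^{1/4}$ whose principal symbol is the fourth root of \eqref{symbM}, and which tends to $\la D\ra^{1/4}$ along the sequence. It is invertible. In the symplectic variable $z=Sv+iS^{-1}v'$ the system becomes
\[
z_t+i(Az+A'\bar z),\qquad A=A^*\in S^2+\Psi^0,\qquad A'=(A')^T\in\Psi^0.
\]
The conjugations below are symplectic, so they preserve $A=A^*$ and $A'=(A')^T$.

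\emph{Removal of $A'$.} Suppose $A'\in\Psi^\beta$ with $\beta\le0$. Let $Z=-\frac i4(S^{-2}A'+A'S^{-2})\in\Psi^{\beta-1/2}$, and conjugate by the exponential of $z\mapsto iZ\bar z$. The commutator of this generator with $iA$ is $z\mapsto(Z\bar A+AZ)\bar z$, and $Z\bar A+AZ\in-iA'+\Psi^{\beta-1/2}$. All other new terms are in $\Psi^{\beta-1/2}$. Thus the order of $A'$ drops by $\frac12$. We repeat this until the order is as negative as we wish.

\emph{Averaging.} Suppose $A$ is the sum of a time independent operator and of $A^\sharp\in\Psi^\beta$, where $\beta\le\frac12$ and $A^\sharp$ has zero time average. Let $Z$ be a periodic self-adjoint primitive of $A^\sharp$. Each commutator with $Z$ lowers the order by at least $\frac12$. Taylor's formula, with arbitrarily many terms, gives
\[
e^{iZ}(\p_t+iA)e^{-iZ}\in\p_t+i(A-A^\sharp)+\Psi^{\beta-1/2}.
\]
After finitely many steps we reach $\p_t+iA+R$, where $A\in\Psi^{1/2}$ is self-adjoint and independent of $t$. Its principal symbol is the time average of the square root of \eqref{symbM}. Each time derivative of $e^{\pm iZ}$ costs half a derivative in $x$. Taking enough steps in both procedures, we can therefore arrange that $\p_t^jR(t)$ is bounded from $H^{-m'}(\T)$ to $H^{m'}(\T)$ for $j\le m'$.

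\emph{Diagonalization.} Let $\phi_k$, $k\in\Gamma$, be an orthonormal eigenbasis of $A$, labeled so that the eigenvalues $\mu_k$ increase with $|k|$. By G\aa rding's inequality and the min-max principle, $\mu_k$ is comparable to $|k|^{1/2}$ for large $|k|$. By elliptic regularity, the unitary map $e_k\mapsto\phi_k$ and its inverse are bounded on every $H^s(\T)$.

On the regions $\la\xi\ra\le\la k\ra/C$ and $\la\xi\ra\ge C\la k\ra$, the operator $A-\mu_k$ is elliptic with parameter $\mu_k$. The parametrix shows that the Fourier coefficients of $\phi_k$ are $O((\la\xi\ra+\la k\ra)^{-\infty})$ there. So the unitary map is scale preserving of order $0$, and we conjugate by it.

The only factors of $U_1^{\pm1}$ and $U_2^{\pm1}$ of positive order come from $T$, the triangular operators and $S$. Their orders add up to less than $3$.
\end{proof}

\begin{prop}\label{cutoff}
For every integer $m\ge1$ there is an integer $s$ with the following property. Let $u,g\in\cS$ be smooth, with $\|u\|_s+|\om-1|\le1/s$, and let $N\ge s$. Then there is $g'\in E_{sN}$ such that
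\[
\|P_N(g-g')\|\le N^{-m}\|g\|,\qquad \|Lg'\|_2\le N^9\|P_{sN}Lg\|+N^{-m}\|g\|.
\]
\end{prop}

\begin{proof}
If this failed for every $s$, the counterexamples would form a null sequence with $N\to\infty$. It suffices to prove the conclusion for the late terms of such a sequence.

Apply Proposition \ref{average} with $m'$ large in terms of $m$. Put $z=U_2g$, so that $\|z\|_{-3}\le C\|g\|$. Put $n=m+10$ and $\mathfrak e=N^{-m-6}\|g\|$. Let $K=CN$, where $C$ is such that \eqref{local} holds for $U_2^{-1}$. Let $\Pi_j$ project onto $\{|l|\le jK,\ |k|\le K\}$, and let $\Delta_j=\Pi_{n+j}-\Pi_{n-j}$ for $1\le j\le n$. These projections commute with $\p_t+i\mu$.

Consider the matrix elements of $R$ which have one index in the range of $\Pi_{2n}$ and satisfy $\max(|l-l'|,|k|,|k'|)\ge K$. Applied to $z$, any collection of them contributes $O(\mathfrak e)$ in $H^5$. This applies to $\Delta_jR(1-\Delta_{j+1})z$ and to $[R,\Pi_n](1-\Delta_1)z$.

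For $j<n$ we have $|l+\mu_k|\ge K/2$ on the range of $\Delta_j$. Hence
\[
\|\Delta_jz\|\le CN^{-1}\big(\|\Pi_{2n}\cA z\|+\|\Delta_{j+1}z\|\big)+C\mathfrak e.
\]
Since $\|\Delta_nz\|\le CN^3\|g\|$, iteration gives $\|\Delta_1z\|\le C\|\Pi_{2n}\cA z\|+C\mathfrak e$. From $\cA\Pi_nz=\Pi_n\cA z+[R,\Pi_n]z$ and $\cA z=U_1^{-1}Lg$, we obtain
\[
\|\cA\Pi_nz\|_5\le CN^5(\|\Pi_{2n}\cA z\|+\mathfrak e)\le CN^8\|P_{C'N}Lg\|+CN^5\mathfrak e
\]
for a large constant $C'$. By \eqref{local}, $g'=P_{C'N}U_2^{-1}\Pi_nz$ satisfies both required inequalities for large $N$.

Finally, average $g'$ over the finite symmetry group which defines $\cS$. The group acts isometrically, fixes $g$, and commutes with $L$ and $P_N$. So the inequalities are preserved.
\end{proof}

\section{Proof}\label{proof}

We now prove the Main Theorem. Throughout, $\om=\om(\ep)$, and a bar denotes the time average. The argument has four steps, one in each subsection.
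\begin{enumerate}
\item We solve the bifurcation equation and obtain a formal solution.
\item We show that $L$ has an approximate null vector in $E_N$ only for a small set of amplitudes.
\item For the other amplitudes we construct an approximate inverse of $L$.
\item We correct the formal solution by iteration.
\end{enumerate}

The following expansions are used in the first two steps. Suppose $u=\ep u_1+\ep^2u_2$, where $u_2\in\cS$ is any trigonometric polynomial. Then
\[
X=(x,0)+\ep\cos t\,(\nabla w,w)+\ep^2X_2+O(\ep^3),
\]
and we write $Y_2$ for the horizontal part of $X_2$. Both $\det\nabla Y$ and $a\circ Y$ equal $1-\ep w\cos t+O(\ep^2)$. The function $a\circ Y=1+\om(B\circ Y)_t$ has time average $1$. Hence
\begin{equation}\label{rho}
\rho=1+\ep^2\rho_2+O(\ep^3),\qquad \bar\rho_2=\tfrac12\det\nabla^2w+\dv\bar Y_2,
\end{equation}
and $\bar\rho_2$ is also the average of the second order coefficient of $\det\nabla Y$. We write
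\[
\Lambda=D+\ep\cos t\,\Lambda_1+\ep^2\Lambda_2+O(\ep^3),\qquad M=D+\ep M_1+\ep^2M_2+O(\ep^3).
\]
By \eqref{defM} and \eqref{rho},
\begin{equation}\label{M12}
M_1=\cos t\,\Lambda_1,\qquad \bar M_2=-2\om_2D+\bar\Lambda_2-\tfrac12(\bar\rho_2D+D\bar\rho_2).
\end{equation}

To compute $\Lambda$ we use exact harmonic functions. For $k\in\Gamma$ let $r=|k|$ and $\mathbf k=(ik,r)$. Then
\begin{equation}\label{harm}
\Lambda e^{\mathbf k\cdot X}=(\mathbf k\cdot\mathbf n)\,e^{\mathbf k\cdot X},\qquad \mathbf n=\det\nabla Y\,(-\nabla\eta\circ Y,1).
\end{equation}
For $p\in\cP$ put
\[
\delta_p=|k+p|-r\in[-1,1],\qquad c_p=r-k\cdot p=\tfrac12(1-\delta_p)(2r+1+\delta_p),\qquad c=\sum_{p}c_pe_p.
\]
The first order coefficients of $\mathbf k\cdot X$ and $\mathbf k\cdot\mathbf n$ are $c\cos t$ and $-c\cos t$. So \eqref{harm} gives
\begin{equation}\label{Lam1}
\Lambda_1e_k=(r-1-D)(ce_k)=-\sum_p(1+\delta_p)c_p\,e_{k+p}.
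\end{equation}
Note that $(1+\delta_p)c_p=\frac12(1-\delta_p^2)(|k|+|k+p|+1)$ is symmetric in $k$ and $k+p$.

\subsection{The Bifurcation Equation}

Here all functions are trigonometric polynomials in $\cS$, and all series in $\ep$ are formal. Write
\[
F(u,\om)=L_0u+(\om-1)Ju+F_2(u)+F_3(u)+\cdots,\qquad Ju=(\psi_t,-\eta_t).
\]
By translation invariance, the homogeneous terms $F_j$ preserve trigonometric polynomials. The kernel of $L_0$ is $\cK=\bigoplus_{l\ge1}\cK_l$, where
\[
\cK_l=\{(l\phi\cos lt,-\phi\sin lt)\in\cS:\ D\phi=l^2\phi\}.
\]
Let $\Pi$ be the orthogonal projection onto $\cK$. The operator $L_0$ is invertible on the trigonometric polynomials orthogonal to $\cK$.

Each $\cK_l$ is finite dimensional, and $\cK_1=\R u_1$. The latter is clear in case (H). In case (R) it follows from \eqref{parity}: if $j_1+j_2$ is odd and $j_1j_2\ne0$, then $|j_1p_1+j_2p_2|>\big||j_1|-|j_2|\big|\ge1$.

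Since $(l+l')^2>l^2+l'^2$ for $l,l'\ge1$, the triangle inequality for wave vectors shows that $\Pi F_2=0$ on $\cK$. Put $u=\ep z+\ep^2y$, with $z\in\cK$ and $\Pi y=0$. The equation $(1-\Pi)F=0$ has a unique formal solution $y(z,\ep)$, with leading term $y_0(z)=-L_0^{-1}F_2(z)$. Then
\begin{equation}\label{LS}
F(\ep z+\ep^2y(z,\ep),\om)=\ep^3\big(\cR(z)+O(\ep)\big),\qquad
\cR(z)=\Pi\big(\om_2Jz+F_3(z)+dF_2(z)y_0(z)\big).
\end{equation}
Differentiating in the direction $z_0\in\cK$, at any $z=u_1+O(\ep)$, gives
\begin{equation}\label{dLS}
L\,(z_0+\ep\,d_zy\,z_0)=\ep^2\,d\cR(u_1)z_0+O(\ep^3).
\end{equation}

\begin{Lemma}\label{first}
We have $\cR(u_1)=0$. The operator $d\cR(u_1)$ preserves each $\cK_l$ and is nonzero on $\cK_1$.
\end{Lemma}

\begin{proof}
Using $|\nabla w|^2-w^2=-\frac12D^2w^2$ and (G1), we find
\begin{align*}
F_2(u_1)&=\Big(-\tfrac18(1-\cos2t)D^2w^2,\ \tfrac14\sin2t\,(2D-D^2)w^2\Big),\\
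y_0(u_1)&=\Big(\tfrac18(1-\cos2t)D^2w^2-2\cos2t\,\chi,\ \sin2t\,\chi\Big),\qquad \chi=\frac{D(1-D)}{2(4-D)}w^2.
\end{align*}
Moreover, with $u_1=(\eta_1,\psi_1)$,
\[
\la Ju_1,u_1\ra=-\kappa,\qquad \la F_3(u_1),u_1\ra=2\la\psi_1,G_2(\eta_1)\psi_1\ra=\tfrac14\la w^2,(D-1)w^2\ra,
\]
\[
\la dF_2(u_1)y_0,u_1\ra=2\la F_2(u_1),y_0\ra=\Big\la w^2,\Big(-\frac{3D^4}{64}+\frac{D^2(1-D)^2}{4(4-D)}\Big)w^2\Big\ra.
\]
By \eqref{om2}, $\la\cR(u_1),u_1\ra=0$. The wave vectors in $\cR(u_1)$ have length at most $3$, so $\cR(u_1)\in\cK_1$. Thus $\cR(u_1)=0$.

The operator $d\cR(u_1)$ moves wave vectors by at most $2$, while distinct positive squares differ by at least $3$. So it preserves $\cK_l$. By homogeneity, $d\cR(u_1)u_1=-2\om_2\Pi Ju_1\ne0$.
\end{proof}

To treat $l\ge2$ we need two elementary lemmas. Let $\Gamma_l$ be the set of $k\in\Gamma$ with $|k|=r=l^2$, subject to \eqref{parity} in case (R). For $k\in\Gamma_l$ and $p,p'\in\cP$ with $|k+p+p'|=r$, define
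\begin{equation}\label{W12}
W_1=\tfrac12(c_p-c_{p'})^2+\tfrac12(\delta_pc_p^2+\delta_{p'}c_{p'}^2),\qquad
W_2=\frac12\sum\frac{(1-\delta)(1+\delta)^2c^2}{4r-(1-\delta)^2}.
\end{equation}
Here and in the next proof, $\sum$ runs over the two terms $(\delta,c)=(\delta_p,c_p)$ and $(\delta_{p'},c_{p'})$.

\begin{Lemma}\label{ineq}
Let $r\ge4$. If $p'=-p$, then $W_1-W_2\ge0$. If $p'\ne-p$, then $|W_1-W_2|\le\frac{169}{160}r+\frac94$.
\end{Lemma}

\begin{proof}
For $0\le d\le2$ and $r\ge4$ we have $(1-\frac d{2(r+1)})^2\le1-\frac{d^2}{4r}$. Taking $d=1-\delta$ and using $(1+\delta)c=(1-\delta^2)(r+1-\frac d2)$, we get
\begin{equation}\label{W2}
0\le W_2\le\frac\Theta2\sum(1-\delta)(1-\delta^2)^2,\qquad \Theta=\frac{(r+1)^2}{4r}\le\frac{25r}{64}.
\end{equation}
Write $\delta_p=\beta+\alpha$, $\delta_{p'}=\beta-\alpha$, $\lambda=r+\beta$ and $\sigma=\frac14|p+p'|^2\in[0,1]$. Then $k\cdot(p+p')=-2\sigma$ and $k\cdot(p-p')=2\alpha\lambda$. Hence $c_p=r+\sigma-\alpha\lambda$ and $c_{p'}=r+\sigma+\alpha\lambda$, and
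\begin{equation}\label{W1}
W_1=2\alpha^2\lambda(\beta-\sigma)+\beta\big((r+\sigma)^2+\alpha^2\lambda^2\big).
\end{equation}

Suppose $p'=-p$, so that $\sigma=0$. The parallelogram law gives $4r\beta=\sum(1-\delta^2)\ge0$. Thus $W_1\ge\beta r^2=\frac r4\sum(1-\delta^2)$. Since $(1-\delta)(1-\delta^2)\le\frac{32}{27}$, \eqref{W2} gives $W_2\le\frac{25r}{108}\sum(1-\delta^2)\le W_1$.

Suppose $p'\ne-p$. In orthonormal coordinates whose second axis points along $p+p'$, we have $k=(\sqrt{r^2-\sigma},-\sqrt\sigma)$ and $\{p,p'\}=\{(\pm\sqrt{1-\sigma},\sqrt\sigma)\}$. Therefore
\[
\alpha^2=1-\sigma,\qquad \lambda=\sqrt{r^2-\sigma}\in[r-\tfrac14,r],\qquad \beta=-\frac\sigma{r+\lambda}.
\]
Using $\lambda|\beta|\le\frac\sigma2$ and $(r+1)^2\le(2r-\frac14)(\frac r2+\frac54)$ in \eqref{W1}, we get
\[
|W_1|\le\sigma(1-\sigma)\big(\tfrac52r+1\big)+\sigma\big(\tfrac r2+\tfrac54\big).
\]
Also
\[
\tfrac12\sum(1-\delta)(1-\delta^2)=\sigma+|\beta|(3\sigma-2)-\beta^2-|\beta|^3\le\sigma(1+|\beta|).
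\]
So \eqref{W2} gives $W_2\le\Theta(1+|\beta|)\sigma\le(\frac r4+1)\sigma$. Adding the two bounds,
\[
|W_1-W_2|\le r\big(\tfrac{13}4\sigma-\tfrac52\sigma^2\big)+\big(\tfrac{13}4\sigma-\sigma^2\big)\le\tfrac{169}{160}r+\tfrac94.\qedhere
\]
\end{proof}

\begin{Lemma}\label{count}
Let $k\in\Gamma_l$. The number of ordered pairs $(p,p')\in\cP^2$ with $p'\ne-p$ and $|k+p+p'|=r$ is at most $\kappa/2$ if $l=2$, and at most $3\kappa/4$ if $l\ge3$.
\end{Lemma}

\begin{proof}
The circle of radius $r$ about $0$ meets the unit circle about $k+p$ in $k$ and at most one other point. So $p$ determines $p'$, and $p\mapsto p'$ is an involution of a subset of $\cP$. We bound the size of this subset. The condition on a pair is $k\cdot(p+p')=-1-p\cdot p'<0$.

In case (R), suppose the subset has at least three elements. A vector $p$ is fixed exactly when $k\cdot p=-1$, so there are at most two fixed points. Hence there is a 2-cycle, and after changing signs it is $\{p_1,p_2\}$. Now $k\cdot(p_1+p_2)<0$, so $\{-p_1,-p_2\}$ is not a 2-cycle, and $-p_1,-p_2$ are not both fixed. Thus there are exactly three elements. With $\vartheta=p_1\cdot p_2$, we may assume $k\cdot p_1=1$ and $k\cdot p_2=-2-\vartheta$. For $k=j_1p_1+j_2p_2$ this reads
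\[
j_2\vartheta=1-j_1,\qquad (j_1+1)\vartheta=-(j_2+2).
\]
Eliminating $\vartheta$ gives $j_1^2=(j_2+1)^2$. So $j_1+j_2$ is odd, and $l\ne2$ by \eqref{parity}.

In case (H), the only lattice vectors of length $4$ are $4p$, $p\in\cP$. Their mutual distances are at least $4$, so there are no pairs when $l=2$. Let $r\ge9$. Suppose two of the points $k+p+p'$ lie on the same side of $k$ along the circle. Together with $k$ they form a lattice triangle with sides at most $2$ and circumradius $r$. Its area is at most $2/r<\sqrt3/4$, which is impossible. So there are at most two values of $p+p'$, and at most four ordered pairs.
\end{proof}

\begin{prop}\label{formal}
The operator $d\cR(u_1)$ is bijective on $\cK$. Consequently $F(u,\om(\ep))=0$ has a formal solution $\sum_{j\ge1}\ep^ju_j$ whose coefficients are trigonometric polynomials in $\cS$. For every trigonometric polynomial $g\in\cS$ there is a polynomial $z(\ep)$, with smooth coefficients, such that
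\begin{equation}\label{solv}
L(\ep u_1+\ep^2u_2,\om(\ep))\,z(\ep)=\ep^2g+O(\ep^3).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{first}, for the first claim it suffices to prove injectivity on $\cK_l$, $l\ge2$. Suppose $z_0=(-l\phi\cos lt,\phi\sin lt)\in\cK_l$ is in the kernel. Take $u=\ep u_1+\ep^2y_0(u_1)$. By \eqref{dLS} and Lemma \ref{Hill}, there is $v=\phi\sin lt+\ep v_1+\ep^2v_2$, odd in $t$, with $\cH v=O(\ep^3)$.

Let $d=r+1-D$. On the harmonics $l\pm1$, the operator $\p_t^2+D$ acts as $-(d\pm2l)$. On the modes $e_{k+p}$, $k\in\Gamma_l$, we have $0\le d\le2$, so this is invertible. The equation of order $\ep$ shows that the part of $v_1$ on these modes is
\[
\tfrac12\sum_\pm\sin((l\pm1)t)\,(d\pm2l)^{-1}\Lambda_1\phi.
\]
The operator $M_2$ contains only the time harmonics $0$ and $2$. Since $l\ge2$, only $\bar M_2$ couples $\sin lt$ to itself. Let $\Pi_l$ project onto the wave vectors in $\Gamma_l$. The equation of order $\ep^2$ gives
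\[
\mathcal W\phi=0,\qquad \mathcal W=\Pi_l\Big(2\bar M_2-\Lambda_1\frac d{4r-d^2}\Lambda_1\Big)\Pi_l.
\]

We compute $\bar\Lambda_2$ from \eqref{harm}. Let $\eta_2$ be the first component of $y_0(u_1)$. The second order coefficient $\mathbf n_2$ of $\mathbf n$ has horizontal part
\[
\tfrac12\cos^2t\,\nabla(w^2-|\nabla w|^2)-\nabla\eta_2.
\]
Its average vanishes, because $\bar\eta_2=\frac18D^2w^2=\frac14(w^2-|\nabla w|^2)$. Hence $\mathbf k\cdot\bar{\mathbf n}_2=r\bar\rho_2$. The terms of order $\ep^2$ in \eqref{harm} are
\[
\Lambda_2e_k+\cos^2t\,\Lambda_1(ce_k)=(\mathbf k\cdot\mathbf n_2-c^2\cos^2t)e_k+(r-D)\big((\mathbf k\cdot X_2+\tfrac12c^2\cos^2t)e_k\big).
\]
The last term is annihilated by $\Pi_l$. Together with \eqref{M12}, this gives for $k\in\Gamma_l$
\[
2\Pi_l\bar M_2e_k=-4\om_2r\,e_k-\Pi_l\big(c^2e_k+\Lambda_1(ce_k)\big).
\]
By \eqref{Lam1}, each ordered pair $(p,p')$ with $|k+p+p'|=r$ therefore contributes
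\[
-c_pc_{p'}+(1+\delta_p)c_p^2-\frac{(1-\delta_p)(1+\delta_p)^2c_p^2}{4r-(1-\delta_p)^2}
\]
to the coefficient of $e_{k+p+p'}$ in $\mathcal We_k$. Symmetrizing in $p,p'$ and comparing with \eqref{W12}, we obtain
\[
\mathcal We_k=-4\om_2r\,e_k+\sum_{|k+p+p'|=r}(W_1-W_2)\,e_{k+p+p'}.
\]
By \eqref{twist} and Lemma \ref{ineq}, the diagonal entries of $\mathcal W$ are at least $\kappa r$. The bound $\frac{169}{160}r+\frac94$ is less than $2r$ for $r=4$, and less than $\frac43r$ for $r\ge9$. By Lemma \ref{count}, $\mathcal W$ is strictly diagonally dominant. Hence $\phi=0$.

We can now solve for $z=u_1+\ep z_1+\cdots$ in \eqref{LS} order by order, which gives the formal solution. For \eqref{solv}, use \eqref{dLS} at this solution with $d\cR(u_1)z_0=\Pi g$. Then truncate and add $\ep^2L_0^{-1}(1-\Pi)g$.
\end{proof}

\subsection{The Resonance Set}

From now on $u_j$ are the coefficients given by Proposition \ref{formal}. We first show that $L$ increases with $\ep$ on its approximate null vectors, at every frequency.

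\begin{prop}\label{mono}
There is an integer $s$ with the following property. Let $0<\ep\le1/s$, and let $u,\dot u\in\cS$ be smooth, with
\begin{equation}\label{jet}
\|u-\ep u_1-\ep^2u_2\|_s\le\ep^2/s,\qquad \|\dot u-u_1-2\ep u_2\|_s\le\ep/s.
\end{equation}
Let $\dot L$ be the derivative of $L$ at $(u,\om(\ep))$ in the direction $(\dot u,\om'(\ep))$. Then every smooth $h\in\cS$ with $\|Lh\|_2\le\ep^3\|h\|$ satisfies
\[
\la\dot Lh,h\ra\ge\frac\ep s\|h\|^2.
\]
\end{prop}

\begin{proof}
Otherwise there is a counterexample for each $s$. Along this null sequence $\ep\to0$, and in $\Psi^1$
\[
M=D+\ep M_1+O(\ep^2),\qquad \dot M=M_1+2\ep M_2+o(\ep).
\]
Let $(\zeta,v)=Th$. Lemma \ref{Hill} gives $\|\zeta\|_1+\|\cH v\|_1\le C\ep^3\|h\|$. By \eqref{hv}, we may normalize $h$ by $\|v_t\|^2+\la Dv,v\ra=2$, and then $\|h\|\le C$. Differentiating the factorization of $L$ gives
\[
\la\dot Lh,h\ra=\la\dot Mv,v\ra+2\la(\zeta,\cH v),\dot Th\ra=\la\dot Mv,v\ra+O(\ep^3).
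\]
We reach a contradiction by showing that $\ep^{-1}\la\dot Mv,v\ra$ has a positive limit along a subsequence.

\emph{Step 1: the mass escapes to high frequency.} For a trigonometric polynomial $g\in\cS$, \eqref{solv} and \eqref{jet} give $\la h,g\ra=\ep^{-2}\la Lh,z(\ep)\ra+o(1)\to0$. So $h$, and hence $v$, tends to $0$ weakly. The normalization bounds $v$ in $H^{1/2}$, so $\|v\|\to0$. Also $\la\cH v,v\ra\to0$, which gives $\la Dv,v\ra\to1$.

After passing to a subsequence, the sharp G\aa rding inequality yields a defect measure as in \cite{G}. This is a probability measure $\mathfrak m$ in the variables $(t,x,\theta)$, $|\theta|=1$, such that
\[
\la Av,v\ra\to\int(\text{principal symbol of }A)\,d\mathfrak m
\]
for every real classical $A\in\Psi^1$. It is even in $\theta$ because $v$ is real.

\emph{Step 2: a virial identity.} Let $b(t)$ be real symmetric and $\gamma(t)$ real antisymmetric. Integration by parts in $t$ gives
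\begin{equation}\label{virial}
\begin{aligned}
2\la\cH v,\,bv_t-\tfrac12b_tv+\gamma v\ra={}&\la([b,M]-2\gamma_t)v,v_t\ra\\
&-\la(\tfrac12b_{ttt}+2b_tM+bM_t-[M,\gamma])v,v\ra.
\end{aligned}
\end{equation}
For fixed $b\in\Psi^0$ and $\gamma\in\Psi^1$, the left side is $O(\ep^3)$. Terms on the right whose operator has order $0$ tend to $0$, since $\|v\|\to0$.

Taking $\gamma=0$ and arbitrary classical $b\in\Psi^0$ shows that $\mathfrak m$ is invariant under translations in $t$. Taking $b=0$ and arbitrary time independent classical $\gamma\in\Psi^1$ shows that $\mathfrak m$ is invariant under the flow of $\theta\cdot\nabla_x$.

\emph{Step 3: removal of $M_1$.} Let the subscripts $\parallel$ and $\perp$ denote derivatives, or components, along $\theta$ and $\theta^\perp$. Define the real symmetric operator
\[
b_0e_k=-\sum_p\frac{(1-\delta_p^2)(|k|+|k+p|+1)}{2(|k|+|k+p|)-1-\delta_p^2}\,e_{k+p}.
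\]
The denominator vanishes only when $k=0$ or $k+p=0$. The numerator then vanishes too, and we take the term to be $0$. The operator $b_0$ is classical of order $0$, with principal symbol $\frac12w_{\perp\perp}$. By \eqref{Lam1}, the principal symbol of $M_1$ at $\xi=\theta$ is $w_{\perp\perp}\cos t$.

Take $b=b_0\sin t$ and $\gamma=\frac12[D,b_0]\cos t$. If $M$ is replaced by $D$, the first term on the right of \eqref{virial} vanishes. The second equals $-\la M_1v,v\ra$, as one sees by comparing matrix elements with \eqref{Lam1}. For the actual $M$, \eqref{virial} therefore gives
\[
\ep^{-1}\la M_1v,v\ra=-\la(2b_tM_1+b\,\p_tM_1)v,v\ra+o(1)\to-\int w_{\perp\perp}^2(\cos^2t-\tfrac12\sin^2t)\,d\mathfrak m.
\]
Let $m_2$ be the principal symbol of $M_2$ at $\xi=\theta$. By invariance in $t$,
\begin{equation}\label{limit}
\ep^{-1}\la\dot Mv,v\ra\to\int\big(2\bar m_2-\tfrac14w_{\perp\perp}^2\big)\,d\mathfrak m.
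\end{equation}

\emph{Step 4: the sign.} We have
\[
|\p_\perp X|=1+\ep w_{\perp\perp}\cos t+\ep^2\big(\tfrac12\cos^2t\,(w_{\parallel\perp}^2+w_\perp^2)+\theta^\perp\cdot\p_\perp Y_2\big)+O(\ep^3).
\]
By \eqref{symbM} and \eqref{rho}, the integrand in \eqref{limit} is
\[
-4\om_2+\Big[\tfrac12w_\perp^2+\tfrac32w_{\parallel\perp}^2-w_{\parallel\parallel}w_{\perp\perp}-\tfrac14w_{\perp\perp}^2\Big]-2\p_\parallel(\theta\cdot\bar Y_2).
\]
By Step 2 we may average it along lines of direction $\theta$. This removes the last term. In the bracket it leaves only the terms $e_{p+p'}$ with $p'_\parallel=-p_\parallel$.

Put $\sigma=p_\perp^2$, and note that $0\le\sigma-\frac34\sigma^2\le\frac13$. The pair $(p,-p)$ has coefficient $\sigma-\frac34\sigma^2$. The only other possible partner of $p$ has $p'_\perp=p_\perp$, and that pair has coefficient $-3(\sigma-\frac34\sigma^2)$. So the averaged bracket is at least $-\frac23\kappa$. By \eqref{twist}, the limit in \eqref{limit} is at least $\frac13\kappa>0$.
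\end{proof}

\begin{Lemma}\label{measure}
Let $I\subset[\ep_0,2\ep_0]$ be an interval. Let $u(\ep)$, $\ep\in I$, be a $C^2$ family of smooth elements of $\cS$. Assume that \eqref{jet} holds with $\dot u=\p_\ep u$, and that $\|\p_\ep^2u\|_8\le2\|u_2\|_8+1$. Write $L(\ep)=L(u(\ep),\om(\ep))$. If $\ep_0$ is small, $N\ge1/\ep_0$ and $\delta>0$, then the resonance set
\[
\{\ep\in I:\ \|L(\ep)h\|_2\le\delta\ \text{ for some }h\in E_N\text{ with }\|h\|=1\}
\]
has measure at most $N^{65}\delta$.
\end{Lemma}

\begin{proof}
We may assume $s\ge8$ and $\delta\le N^{-65}$. We have $\dim E_N\le N^4$. By the analyticity of $F$, $\|\p_\ep^jL(\ep)h\|_2\le N^9\|h\|$ for $h\in E_N$ and $j\le2$.

Split $I$ into at most $N^{40}$ pieces of length at most $N^{-40}$, and fix a point $\ep_*$ in one piece. Let $\ep_i$ be resonant points of this piece at mutual distances at least $N^{20}\delta$, with corresponding unit vectors $h_i$. Since $L$ is symmetric, $|\la(L(\ep_i)-L(\ep_j))h_i,h_j\ra|\le2\delta$. Dividing by $\ep_i-\ep_j$ gives
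\[
|\la\dot L(\ep_*)h_i,h_j\ra|\le2N^{-20}+N^{-31},\qquad i\ne j.
\]
On the other hand $\|L(\ep_*)h_i\|_2\le\delta+N^{-31}\le\ep_*^3$. So Proposition \ref{mono} gives $\la\dot L(\ep_*)h_i,h_i\ra\ge N^{-2}$.

If there were $\dim E_N+1$ such points, the matrix $\la\dot L(\ep_*)h_i,h_j\ra$ would be strictly diagonally dominant. The $h_i$ would then be linearly independent, which is impossible. Hence the resonant part of each piece is covered by at most $N^4$ intervals of length $2N^{20}\delta$.
\end{proof}

\subsection{Bounds on an Approximate Inverse of $L$}

A lower bound for $L$ on $E_N$ does not by itself allow us to solve $Lh=\phi$, because $L$ does not preserve $E_N$. The cutoff of Section \ref{NF} supplies what is missing.

\begin{prop}\label{inverse}
For every integer $\tau\ge1$ there is an integer $s$ such that the following holds for all large $N$. Let $u\in\cS$ be smooth, with $\|u\|_s+|\om-1|\le1/s$, and suppose
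\begin{equation}\label{NR}
\|Lh\|_2\ge N^{-\tau}\|h\|\quad\text{for all }h\in E_N.
\end{equation}
Then there is a linear map $\mathcal T:E_{N/s}\to E_N$ with
\[
\|\mathcal T\phi\|\le N^{\tau+10}\|\phi\|,\qquad \|L\mathcal T\phi-\phi\|\le N^{-2}\|\phi\|.
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{cutoff} with $m=\tau+4$ and with $N/s$ in place of $N$. Then apply \eqref{NR} to $g'$. For large $N$ and all smooth $g\in\cS$ this gives
\[
\|P_{N/s}g\|\le N^{\tau+9}\|P_NLg\|+N^{-3}\|g\|.
\]
So for $\phi\in E_{N/s}$, the functional $(N^{\tau+9}P_NLg,N^{-3}g)\mapsto\la\phi,g\ra$ has norm at most $\sqrt2\|\phi\|$ on a subspace of $E_N\times(\cS\cap L^2)$. Let $(h,h')$ be its Riesz representative in the closure of that subspace. It depends linearly on $\phi$. Since $L$ is symmetric and preserves $\cS$, we have $\phi=N^{\tau+9}Lh+N^{-3}h'$. Put $\mathcal T\phi=N^{\tau+9}h$.
\end{proof}

\subsection{The Nash-Moser Iteration}

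Fix an integer $m\ge2$, and let $\tau=m+70$ and $\tau'=\tau+25$. Choose $s\ge\max(m,8)$ so that Propositions \ref{mono} and \ref{inverse} hold; both remain true when $s$ is increased. Put $Q=s+\tau+12+\tau'(\tau+11)$. In what follows $\ep_0$ is small in terms of $m$. Define
\[
N_0=\ep_0^{-1},\qquad N_{n+1}=N_n(\log N_n)^3,\qquad \mathfrak e_0=N_0^{-Q},\qquad \mathfrak e_{n+1}=\mathfrak e_n/N_{n+1}.
\]
Since $(N_{n+1}/N_n)^Q\le N_{n+1}$ and $n\le\log N_n$, we have
\begin{equation}\label{scales}
\mathfrak e_n\le N_n^{-Q},\qquad \log(1/\mathfrak e_n)\le C(\log N_n)^2,\qquad \sum_nN_{n+1}^j\mathfrak e_n<\infty\ \text{ for every }j.
\end{equation}
The last statement follows from the ratio test.

Let $I_0=[\ep_0,2\ep_0)$ and $\ell_0=\ep_0$. For $n\ge1$ choose $\ell_n\in(\frac12N_n^{-\tau'},N_n^{-\tau'}]$ so that $\ell_0/\ell_n$ is a power of $2$. Then $\ell_{n+1}\le\ell_n/4$. Partition $I_0$ into half-open intervals of length $\ell_n$, which we call the intervals of generation $n$. For such an interval $I$, let $\mathbb D_I$ be the complex disc of radius $\ell_n$ about its midpoint $\ep_I$.

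We will retain some intervals in each generation. To each retained $I$ of generation $n$ we attach a holomorphic map $u_I$ from $\mathbb D_I$ to the complexification of $E_{N_n}$, real for real $\ep$, such that on $\mathbb D_I$
\begin{equation}\label{ind}
\|F(u_I,\om)\|\le\mathfrak e_n,\qquad \|u_I-u_{I^-}\|_s\le\ell_n^{\tau+11}.
\end{equation}
Here $I^-$ is the parent of $I$, and the second condition is required for $n\ge1$. We start with $u_{I_0}=\sum_{j\le Q}\ep^ju_j$. Its error is $O(\ep_0^{Q+1})$, so \eqref{ind} holds for $n=0$.

Every point of an interval of generation $i$, or of the disc of one of its descendants, is at distance at least $\ell_i/4$ from the boundary of its disc. So \eqref{ind} and Cauchy's estimates give
\begin{equation}\label{C2}
\|\p_\ep^j(u_I-u_{I_0})\|_s\le\ep_0^{m+3},\qquad j\le2,
\end{equation}
on $I$ and on the discs of its children. In particular, Lemma \ref{measure} applies to $u_I$ on $I$.

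\emph{The inductive step.} Let $I$ be retained in generation $n$, let $I'$ be a child of $I$, and put $N=N_{n+1}$. We retain $I'$ if $L_*=L(u_I(\ep_{I'}),\om(\ep_{I'}))$ satisfies \eqref{NR}. In that case, let $\mathcal T$ be the approximate inverse of $L_*$, extended complex linearly. On $\mathbb D_{I'}$ define
\[
\phi=F(u_I,\om),\qquad h=-\mathcal TP_{N/s}\phi,\qquad u_{I'}=u_I+h.
\]
By \eqref{scales} and the choice of $Q$,
\[
\|h\|_s\le CN^{s+\tau+10}\mathfrak e_n\le CN^{s+\tau+11-Q}\le\ell_{n+1}^{\tau+11}.
\]
The new error is
\[
F(u_{I'},\om)=(1-P_{N/s})\phi+(1-L_*\mathcal T)P_{N/s}\phi+(L(u_I,\om)-L_*)h+O(\|h\|_8^2).
\]
We show that each of the four terms has $L^2$ norm at most $N^{-2}\mathfrak e_n$.

For the second term this is Proposition \ref{inverse}. By \eqref{C2}, the third is at most $N^9\ell_{n+1}N^{\tau+10}\mathfrak e_n$, which suffices by the choice of $\tau'$. The fourth is at most $N^{2\tau+38}\mathfrak e_n^2$, which suffices by \eqref{scales}.

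For the first term, recall that $u_I$ has frequencies $|l|,|k|\le N_n$. Its translates by imaginary vectors of length at most $1/N_n$ are therefore still small in $H^8$. The map $F$ is holomorphic and commutes with translations. It follows that the Fourier coefficients of $\phi$ are bounded by $Ce^{-|(l,k)|/N_n}$. Thus, by \eqref{scales},
\[
\|(1-P_{N/s})\phi\|\le CN_n^3\exp\Big(-\frac{(\log N_n)^3}{2s}\Big)\le N^{-2}\mathfrak e_n.
\]
Since $4N^{-2}\mathfrak e_n\le\mathfrak e_{n+1}$, \eqref{ind} holds for $I'$.

\emph{The discarded intervals.} Suppose the child $I'$ of $I$ is discarded. Then $\|L_*h\|_2<N^{-\tau}$ for some unit vector $h\in E_N$. Let $\hat I$ be the shortest ancestor of $I'$ of length at least $1/N$; it exists because $\ell_0=1/N_0$. The generations after $\hat I$ have $\ell_i<1/N$, so \eqref{ind} gives $\|u_I-u_{\hat I}\|_s\le2N^{-\tau-11}$ on $I$. Hence for every $\ep\in I'$,
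\[
\|L(u_{\hat I}(\ep),\om(\ep))h\|_2\le N^{-\tau}+N^9(\ell_{n+1}+2N^{-\tau-11})\le2N^{-\tau}.
\]
So $I'$ lies in the resonance set of $u_{\hat I}$ on $\hat I$, with $\delta=2N^{-\tau}$. There are at most $N$ possible intervals $\hat I$. By Lemma \ref{measure}, the intervals discarded at this step have total length at most $2N^{66-\tau}=2N^{-m-4}$. The sum over all steps is at most $\ep_0^m$.

\emph{Convergence.} Suppose $\ep$ lies in a retained interval of every generation. For every $j$, the correction made at step $n$ has $H^j$ norm at most $C_jN_{n+1}^{j+\tau+10}\mathfrak e_n$. By \eqref{scales}, the approximations converge in $C^\infty$ to some $u^\ep\in\cS$. By \eqref{ind}, $F(u^\ep,\om(\ep))=0$.

We have shown the following. For each $m$ and all sufficiently small $\ep_0$, smooth solutions exist for $\ep$ in a Borel subset of $[\ep_0,2\ep_0)$ whose complement has measure at most $\ep_0^m$. By \eqref{C2} they satisfy
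\[
\Big\|u^\ep-\sum_{j\le m}\ep^ju_j\Big\|_m\le\ep^m.
\]
Apply this with $\ep_0=2^{-i}$ and $m=m(i)$, for all large $i$. Let $m(i)\to\infty$ so slowly that $2^{-i}$ is sufficiently small for $m(i)$, and that $\sum_{j\le m(i)}\|u_j\|_{m(i)}\le2^i$. The union $\mathcal E$ of the resulting sets satisfies the measure estimate in the Main Theorem, and the solutions have the stated expansion. This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AB} T. Alazard and P. Baldi, \emph{Gravity capillary standing water waves}, Arch. Ration. Mech. Anal. 217 (2015).

\bibitem{AM} T. Alazard and G. M\'etivier, \emph{Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves}, Comm. Partial Differential Equations 34 (2009).

\bibitem{AT} C. J. Amick and J. F. Toland, \emph{The semi-analytic theory of standing waves}, Proc. Roy. Soc. London A 411 (1987).

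\bibitem{BBHM} P. Baldi, M. Berti, E. Haus and R. Montalto, \emph{Time quasi-periodic gravity water waves in finite depth}, Invent. Math. 214 (2018).

\bibitem{BGMR} D. Bambusi, B. Gr\'ebert, A. Maspero and D. Robert, \emph{Growth of Sobolev norms for abstract linear Schr\"odinger equations}, J. Eur. Math. Soc. 23 (2021).

\bibitem{BB} M. Berti and P. Bolle, \emph{Sobolev quasi-periodic solutions of multidimensional wave equations with a multiplicative potential}, Nonlinearity 25 (2012).

\bibitem{BMV} M. Berti, A. Maspero and P. Ventura, \emph{On the analyticity of the Dirichlet-Neumann operator and Stokes waves}, arXiv:2201.04675.

\bibitem{BM} M. Berti and R. Montalto, \emph{Quasi-periodic standing wave solutions of gravity-capillary water waves}, Mem. Amer. Math. Soc. 263 (2020).

\bibitem{BS} P. J. Bryant and M. Stiassnie, \emph{Water waves in a deep square basin}, J. Fluid Mech. 302 (1995).

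\bibitem{CN} W. Craig and D. P. Nicholls, \emph{Traveling two and three dimensional capillary gravity water waves}, SIAM J. Math. Anal. 32 (2000).

\bibitem{CS} W. Craig and C. Sulem, \emph{Numerical simulation of gravity waves}, J. Comput. Phys. 108 (1993).

\bibitem{CW} W. Craig and C. E. Wayne, \emph{Newton's method and periodic solutions of nonlinear wave equations}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{FMT} R. Feola, R. Montalto and S. Terracina, \emph{Time quasi-periodic three-dimensional traveling gravity water waves}, arXiv:2509.10318.

\bibitem{G} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).

\bibitem{IP1} G. Iooss and P. I. Plotnikov, \emph{Small divisor problem in the theory of three-dimensional water gravity waves}, Mem. Amer. Math. Soc. 200 (2009).

\bibitem{IP2} G. Iooss and P. I. Plotnikov, \emph{Asymmetrical three-dimensional travelling gravity waves}, Arch. Ration. Mech. Anal. 200 (2011).

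\bibitem{IPT} G. Iooss, P. I. Plotnikov and J. F. Toland, \emph{Standing waves on an infinitely deep perfect fluid under gravity}, Arch. Ration. Mech. Anal. 177 (2005).

\bibitem{L} D. Lannes, \emph{The Water Waves Problem: Mathematical Analysis and Asymptotics}, Amer. Math. Soc., 2013.

\bibitem{Mo} R. Montalto, \emph{Growth of Sobolev norms for time dependent periodic Schr\"odinger equations with sublinear dispersion}, J. Differential Equations 266 (2019).

\bibitem{Mou} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981).

\bibitem{NWZ} D. P. Nicholls, J. Wilkening and X. Zhao, \emph{Analyticity and stable computation of Dirichlet-Neumann operators for Laplace's equation under quasiperiodic boundary conditions in two and three dimensions}, arXiv:2410.19296.

\bibitem{PP} W. G. Penney and A. T. Price, \emph{Finite periodic stationary gravity waves in a perfect liquid}, Philos. Trans. Roy. Soc. London A 244 (1952).

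\bibitem{PT} P. I. Plotnikov and J. F. Toland, \emph{Nash-Moser theory for standing water waves}, Arch. Ration. Mech. Anal. 159 (2001).

\bibitem{RW} C. H. Rycroft and J. Wilkening, \emph{Computation of three-dimensional standing water waves}, J. Comput. Phys. 255 (2013).

\bibitem{VK} G. R. Verma and J. B. Keller, \emph{Three-dimensional standing surface waves of finite amplitude}, Phys. Fluids 5 (1962).

\bibitem{Z} V. E. Zakharov, \emph{Stability of periodic waves of finite amplitude on the surface of a deep fluid}, J. Appl. Mech. Tech. Phys. 9 (1968).

\end{thebibliography}

\end{document}
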